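# A counterexample to the Benson–Carlson rank conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benson and Carlson conjectured that a finite group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres. We disprove this. For every sufficiently large prime $p$, the rank two groups $SL_3(p)$ and $PSL_3(p)$ do not act freely on any finite complex with the integral cohomology ring of $S^n\times S^m$. The proof compares two primes. At the prime $2$, Morava $E$-theory forces $m$ to be either very close to $n$ or exponentially large in $n$. At the prime $p$, a quantitative form of Smith theory bounds $m$ by a smaller exponential. Steenrod operations and Baker's theorem exclude the nearly equal case.

## 1. Introduction

The *rank* of a finite group is the largest $r$ such that it contains $(\mathbb Z/q)^r$ for some prime $q$. Benson and Carlson [BC] attached to each cohomology class $\zeta$ a chain complex with the homology of a sphere. Tensoring these over a system of parameters gives an algebraic model of a free action on a product of spheres. They conjectured that such actions exist on spaces.

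**Conjecture (Benson–Carlson, 1987).** A finite group of rank $r$ acts freely on a finite CW complex homotopy equivalent to a product of $r$ spheres.

The chains of a space carry a diagonal, so a first question is whether the algebraic spheres do. This happens exactly when $\zeta$ is *productive* [C, Y]. Langer [L] characterized productive classes at the prime $2$ using power operations on Tate cohomology. That obstruction disappears when $\zeta$ is squared. We show that there are further obstructions which no choice of classes removes.

### Previous results

Swan [Sw] proved the conjecture in rank one. Adem and Smith [AS] proved it for rank two $p$-groups, and Klaus [K] for rank three $p$-groups with $p$ odd. Jackson [J], extending [AS], proved it for all rank two groups that do not $p'$-involve
$$Qd(p)=(\mathbb Z/p)^2\rtimes SL_2(p)$$
for an odd prime $p$. The groups $SL_3(p)$ and $PSL_3(p)$ have rank two and contain $Qd(p)$, so they are not covered.

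The known negative results exclude particular constructions or particular dimensions.

* Okay and Yalçın [OY], extending a theorem of Ünlü, showed that the spherical fibration needed for the Adem–Smith construction does not exist over $BQd(p)$. This had also been announced by Grodal.
* Free actions on $S^n\times S^n$ are impossible for $A_4$ (Oliver [O]) and for $Qd(p)$ [OY].
* Rüping, Stephan and Yalçın [RSY] determined the restrictions that Steenrod operations place on $(n,m)$ for $A_4$. Infinitely many pairs remain.

See [HY] for a recent survey. To my knowledge, no counterexample to the conjecture was known in any rank.

### New results

For $1\le n\le m$, an *$(n,m)$-complex* for $G$ is a finite free $G$-CW complex with the integral cohomology ring of $S^n\times S^m$.

**Theorem A.** *There is an effectively computable $p_0$ such that, for every prime $p\ge p_0$, neither $SL_3(p)$ nor $PSL_3(p)$ has an $(n,m)$-complex for any $n,m$. In particular, the Benson–Carlson conjecture is false.*

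Closed manifolds have finite homotopy type, so these groups also have no free action by homeomorphisms on $S^n\times S^m$. Theorem A follows from three results.

**Theorem B.** *There is an absolute constant $C$ such that, if $A_4$ has a $(2a-1,2b-1)$-complex with $a<b$, then $\min(a,b-a)\le C\log b$.*

**Theorem C.** *If $p\ge5$ and $Qd(p)$ has a $(2a-1,2b-1)$-complex with $a<b$, then $b\le a\,p^{16a/(p+1)+4}$.*

**Theorem D.** *Fix $C>0$. For all sufficiently large $p$, neither $SL_3(p)$ nor $PSL_3(p)$ has a $(2a-1,2b-1)$-complex with $0<b-a\le C\log b$.*

The argument does not decide the case of $Qd(p)$ itself, or of small $p$. It also says nothing about the separate conjecture that a free action requires at least $r$ spheres.

## 2. The $k$-invariants

Let $q$ be a prime and $E=(\mathbb Z/q)^2$. Put $S=\mathbb F_q[x,y]$, where $x,y$ is a basis of $H^2(E;\mathbb Z)$. We write $\deg$ for polynomial degree, which is half the cohomological degree. In positive degrees $H^*(E;\mathbb Z)$ is $S\oplus S\tau$ with $|\tau|=3$, and $\tau^2=0$ if $q$ is odd. The ring $H^*(E;\mathbb F_q)$ is free over $S$.

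**Lemma 2.1.** *Let $X$ be an $(n,m)$-complex for $E$ with $n<m$ and trivial action on $H^*(X;\mathbb Z)$. If $q=2$, assume that $n$ and $m$ are odd. Then $n=2a-1$ and $m=2b-1$ are odd. The generators $\alpha\in H^n(X)$ and $\beta\in H^m(X)$ transgress to coprime forms $f,g\in S$ of degrees $a,b$, and*
$$H^*(X/E;\mathbb F_q)=H^*(E;\mathbb F_q)/(f,g).$$

*Proof.* The numbers $n,m$ are not both even; for odd $q$ this holds because $q$ divides $\chi(X)$. We use the integral Serre spectral sequence, with rows $0,n,m,n+m$, and ignore column $0$. Say that a row *hits $S$* if its differential to the bottom row takes a nonzero value in even degree. Since $X/E$ is finite-dimensional, every element of $S$ of large degree must be killed.

The top row cannot be the only row that hits $S$. Its differential would then give an $S$-linear map from a submodule of $S\alpha\beta$ or $S\tau\alpha\beta$ to $S$. Such a map is multiplication by a homogeneous rational function of positive degree, so its image lies in a proper principal ideal.

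Write $d_{n+1}\alpha=\zeta$ and $d_{m-n+1}\beta=\eta\alpha$. Then $\eta\zeta=0$. Suppose that $\zeta$ is not a nonzero element of $S$. Then row $n$ does not hit $S$, and there are two cases.

* Suppose $\eta\ne0$. If $\eta\in S$, the differential is injective on row $m$. If $\eta\in S\tau$, then $n,m$ are both odd, and the differential is injective on $S\beta$, the part of row $m$ of odd total degree. Either way, row $m$ does not hit $S$.
* Suppose $\eta=0$. Then $\zeta=0$; for even $n$ this follows from $0=d(\alpha^2)=2\zeta\alpha$. If $d_{m+1}\beta$ is a nonzero element of $S$, the top row dies and only a principal ideal of $S$ is killed. Otherwise row $m$ does not hit $S$.

Both cases are impossible. So $\zeta=f$ is a nonzero element of $S$. Hence $\eta=0$, and rows $n$ and $n+m$ die. Row $m$ must kill $S/(f)$ in large degrees. This forces $m$ to be odd and the transgression $g$ of $\beta$ to be prime to $f$. The last assertion follows because $f,g$ is a regular sequence in $H^*(E;\mathbb F_q)$. ∎

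The groups in Theorems A–D have no subgroup of index two. They therefore act trivially on $H^*(X;\mathbb Z)$ whenever $n<m$.

For odd $p$, let $\mathcal P=\sum\mathcal P^t$ be the total reduced power, extended linearly to $\overline{\mathbb F}_p[x,y]$. Call a linear form *irrational* if it is not proportional to a form over $\mathbb F_p$.

**Lemma 2.2.** *If a form $h$ has an irrational linear factor of multiplicity exactly $\mu\ge1$, then $h\nmid\mathcal P^\mu h$.*

*Proof.* Write $h=\ell^\mu h_1$ with $\ell=y-cx$ and $c\notin\mathbb F_p$. Modulo $\ell$ we have $\mathcal P^\mu h\equiv(c^p-c)^\mu x^{p\mu}h_1\ne0$. ∎

## 3. The prime 2: proof of Theorem B

### 3.1. Facts about Lubin–Tate space

Let $V=(\mathbb Z/2)^2\subset A_4$. Let $\mathcal E$ be Morava $E$-theory for the height two Honda formal group over $\mathbb F_4$. Its coefficient ring in degree zero is $R=W[[u]]$, where $W=W(\mathbb F_4)$. Let $v$ be the valuation with $v(2)=1$, and let $c\mapsto\bar c$ be the Frobenius of $W$. The Morava stabilizer group $\mathbb S$ acts naturally on $\mathcal E^0(-)$ by $W$-algebra automorphisms. We use two known results.

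**(E1)** ([Dr, §4], [HKR, §§5–6]) We have $\mathcal E^0(BV)=R[[x,y]]/([2](x),[2](y))$. Let $z$ be the formal sum of $x$ and $y$. The image $D$ of this ring in its localization at $xyz$ is Drinfeld's ring of level two structures. It is a complete regular local ring of dimension two with maximal ideal $\mathfrak m=(x,y)$. It carries commuting actions of $\mathbb S$ and $\operatorname{Aut}(V)=\Sigma_3$, and $D^{\Sigma_3}=R$. In $D[[t]]$, the series $[2](t)$ is a unit multiple of $t(t-x)(t-y)(t-z)$.

Comparing the coefficients of $t$ and $t^2$ gives
$$2=\text{unit}\cdot xyz,\qquad u\equiv\text{unit}\cdot(xy+yz+zx)\pmod 2. \tag{3.1}$$

**(E2)** ([GH, §§23, 25]; see also [DH]) The period map gives a coordinate $w$ identifying the disc $v(u)\ge\frac12$ with the disc $v(w)\ge\frac12$, with $w(0)=0$. In this coordinate $\mathbb S$ acts by the transformations
$$w\longmapsto\frac{\bar c\,w+2\bar d}{d\,w+c},\qquad c\in W^\times,\ d\in W.$$

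In particular, $\mathbb S$ preserves each disc $v(u)\ge\rho$ with $\frac12\le\rho\le1$.

Put $v_\rho(\sum c_ku^k)=\inf_k(v(c_k)+k\rho)$. For irrational $\rho$ and $0\ne F\in R$, the infimum is attained at a single index, which we denote $\#_\rho F$. By Weierstrass preparation, it is the number of zeros of $F$ in the disc $v(u)\ge\rho$.

**Lemma 3.1.** *There is a constant $C_0$ with the following property. Let $\rho\in(\frac12,1)$ be irrational, let $\kappa>0$, and let $0\ne F\in R$. Suppose that for each $\sigma\in\mathbb S$ there is a unit $e_\sigma\in R$ with*
$$v_\rho\Big(\frac{\sigma F}{e_\sigma F}-1\Big)\ge\kappa .$$
*Then $v(\#_\rho F)\ge\kappa-C_0$.*

*Proof.* For $\varphi$ analytic on the disc $v(u)\ge\rho$, let $\mu_F(\varphi)$ be the sum of its values at the zeros of $F$ in that disc. Then $\mu_F(\varphi)=\operatorname{Res}(\varphi\,dF/F)$, where we use Laurent expansions convergent for $v_\rho$.

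Put $h=\sigma F/(e_\sigma F)$. Since $\mu_{\sigma F}(\sigma\varphi)=\mu_F(\varphi)$, we have
$$\mu_F(\varphi-\sigma\varphi)=\operatorname{Res}(\sigma\varphi\cdot dh/h).$$
The right side is the constant term of $\sigma\varphi\cdot uh'/h$, and $v_\rho(uh'/h)\ge\kappa$. Hence
$$v\big(\mu_F(\varphi-\sigma\varphi)\big)\ge\kappa+v_\rho(\sigma\varphi). \tag{3.2}$$

By (E2), choose $\sigma_1$ with $\sigma_1w=\lambda w$, where $\lambda=\bar c/c$ is not a root of unity. Choose $\sigma_2$ with $\sigma_2w=(w+2)/(w+1)$. Then
$$\sigma_2w-w=2+\sum_{k\ge1}c_kw^k,\qquad c_k\in\mathbb Z.$$
Since $v(\lambda^k-1)=O(1+\log k)$, the series $\varphi=\sum_{k\ge1} c_kw^k/(\lambda^k-1)$ converges on $v(w)\ge\frac12$. It satisfies
$$2=(\sigma_2w-w)-(\sigma_1\varphi-\varphi).$$
Apply $\mu_F$ and use (3.2). We have $\mu_F(2)=2\,\#_\rho F$. The functions $w,\varphi$ are fixed, and $v_\rho\ge v_{1/2}$ on power series, so the resulting constant is independent of $F$ and $\rho$. ∎

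### 3.2. An invariant ideal

Let $X$ be as in Theorem B, and let $f,g$ be given by Lemma 2.1 for $V$. The form $f$ is invariant under $C_3=A_4/V$. After averaging, so is $g$.

**Lemma 3.2.** *There are $C_3$-invariant elements $z_1,z_2\in D$ which generate an $\mathbb S$-stable ideal and whose $\mathfrak m$-adic initial forms are $f$ and $g$.*

*Proof.* Work $2$-locally, and let $T$ be the cofibre of $X/V\to BV$. Write $H^*(V;\mathbb F_2)=\mathbb F_2[s,t]$ with $s^2=x$ and $t^2=y$, and put $I=(f,g)S$. By Lemma 2.1,
$$\tilde H^*(T;\mathbb F_2)=I\oplus Is\oplus It\oplus Ist .$$
Here $Sq^1$ is the Koszul differential. Its homology $\operatorname{Tor}^S_*(I,\mathbb F_2)$ has dimension three, as does $\tilde H^*(T;\mathbb Q)$. So there are no higher Bocksteins. It follows that all torsion in $\tilde H^*(T;\mathbb Z)$ has order two, that $\tilde H^{\rm even}(T;\mathbb Z)/2=I$, and that the torsion in odd degrees reduces isomorphically onto $I\cdot(xt+ys)$.

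In the Atiyah–Hirzebruch spectral sequence for $\tilde{\mathcal E}^*(T)$, the differential $d_3$ is $v_1$ times the integral lift of the Milnor operation $Q_1$. The class $v_1$ is a non-zero-divisor in $\mathcal E^*/2$. The operation $Q_1$ is $S$-linear, vanishes on $I$, and sends $xt+ys$ to $xy^2+x^2y$. So $d_3$ vanishes in even degrees and is injective on the torsion in odd degrees.

The odd part of the $E_4$-page is therefore torsion-free. All differentials have torsion image, so by induction every even class is a permanent cycle. By completeness of the skeletal filtration, $\tilde{\mathcal E}^0(T)$ is generated over $\mathcal E^0(BV)$ by two elements lifting $f$ and $g$.

Let $z_1,z_2$ be their images in $D$. Filtration $2k$ of $\mathcal E^0(BV)$ is $(x,y)^k$, so their initial forms are $f,g$. The ideal they generate is the image of $\tilde{\mathcal E}^0(T)$, and is therefore stable under $\mathbb S\times C_3$. Averaging $z_1,z_2$ over $C_3$ preserves their initial forms. The averages still generate the ideal, by Nakayama's lemma. ∎

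Put $\Delta=b-a$. For $\sigma\in\mathbb S$, write
$$\sigma z_1=c_{11}z_1+c_{12}z_2,\qquad \sigma z_2=c_{21}z_1+c_{22}z_2. \tag{3.3}$$
The initial forms of $\sigma z_1,\sigma z_2$ are again coprime of degrees $a,b$. Therefore $c_{11},c_{22}$ are units and $c_{21}\in\mathfrak m^\Delta$.

### 3.3. Counting zeros

Choose an irrational $\eta$ with $\Delta/(13b)<\eta<\Delta/(12b)$. Put $\epsilon=\frac13-\eta$ and $\rho=2\epsilon\in(\frac12,\frac23)$. Let $\omega$ be the monomial valuation on $D$ with
$$\omega(x)=\epsilon,\qquad\omega(y)=1-2\epsilon>\epsilon .$$
Since $z\equiv x+y\pmod{xy}$, we have $\omega(z)=\epsilon$, and the transposition $x\leftrightarrow z$ preserves $\omega$. By (3.1), $\omega(2)=1$ and $\omega(u)=\rho$. As $\rho$ is irrational, $\omega$ restricts to $v_\rho$ on $R$.

Put $F_i=\prod_{h\in\Sigma_3}hz_i\in R$. Since $z_i$ is $C_3$-invariant,
$$\omega(hz_i)=\tfrac16v_\rho(F_i)\qquad\text{for all }h\in\Sigma_3 .$$
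The $\mathfrak m$-adic orders of $2$, $u$ and $F_1$ are $3$, $2$ and $6a$. Hence $v_\rho(F_1)\le v_{2/3}(F_1)\le2a$. This gives $\omega(z_1)\le a/3$ and $\#_\rho F_1\le4a$. Also $\omega(z_2)\ge b\epsilon$, so
$$\omega\big(h(z_2/z_1)\big)\ge b\epsilon-a/3\ge\Delta/4 .$$

Take the product of the $\Sigma_3$-conjugates of the first equation of (3.3). This shows that Lemma 3.1 applies to $F_1$, with $\kappa=\Delta/4$ and $e_\sigma=\prod_h hc_{11}$. If $\#_\rho F_1\ne0$, we obtain
$$\Delta/4\le\log_2(4a)+C_0. \tag{3.4}$$

Suppose instead that $\#_\rho F_1=0$. The constant term of $F_1$ then strictly dominates for $v_\rho$, and hence for $v_{2/3}$. So $F_1$ and $F_1(0)$ have the same $\mathfrak m$-adic initial form. It follows that $v(F_1(0))=2a$, that $\omega(z_1)=a/3$, and that $f$ divides a power of $xy(x+y)$.

By $C_3$-invariance, $y\mid f$. So $g$ contains the monomial $x^b$, and $\omega(z_2)=b\epsilon$. Thus $v_\rho(F_2)=3b\rho$, and irrationality of $\rho$ gives $\#_\rho F_2=3b$. Now
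$$\omega\big(h(c_{21}z_1/z_2)\big)\ge\Delta\epsilon+a/3-b\epsilon=a\eta .$$
By the second equation of (3.3), Lemma 3.1 applies to $F_2$ with $\kappa=a\eta$. Hence
$$\frac{\min(a,\Delta)}{26}\le\frac{a\Delta}{13b}\le v(3b)+C_0\le\log_2b+C_0 . \tag{3.5}$$
Each of (3.4) and (3.5) gives the bound in Theorem B. ∎

## 4. The prime $p$: proof of Theorem C

If $m$ were infinite, $X$ would be a homology sphere. The homotopy fixed points of the centre of a Sylow $p$-subgroup would then be a sphere with an impossible Euler class, as in [OY]. For finite $m$ there are no such fixed points. We show that the Euler class can nevertheless be constructed when $m$ is large enough.

Cohomology in this section has coefficients in $k=\mathbb F_p$. View $Qd(p)$ as the group of matrices in $SL_3(p)$ that fix the first basis vector. Let $B$ be its upper triangular subgroup, $P$ its unitriangular subgroup, $Z$ the centre of $P$, and $\bar P=P/Z\cong(\mathbb Z/p)^2$. The $p+1$ subgroups $E$ with $Z<E<P$ are elementary abelian.

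Suppose that $X$ violates Theorem C. With $n=2a-1$ and $m=2b-1$, we then have
$$m>n\,p^{16a/(p+1)+4}. \tag{4.1}$$

### 4.1. The first $k$-invariant

Let $\zeta\in H^{2a}(Qd(p))$ be the transgression of $\alpha$. For $H\le P$, the module $H^*(BH,X_{hH})$ agrees through degree $m$ with the free $H^*(H)$-module on a class $U$ of degree $2a$. This class is natural in $H$, is the reduction of an integral class, and maps to $\zeta|_H$. Since $m\ge2pa$, we can write $\mathcal PU=w_HU$.

By Lemma 2.1, each $f_E=\zeta|_E$ is a nonzero form. Since $\mathcal Pf_E=w_Ef_E$, Lemma 2.2 shows that $f_E$ is a product of linear forms over $k$. Let $N_E$ be the multiplicity of the linear form that vanishes on $Z$. Restricting $w_E$ gives
$$w_Z=(1+z^{p-1})^{a-N_E},\qquad 0\ne z\in H^2(Z). \tag{4.2}$$
So $N_E=N$ is independent of $E$. On the normal subgroup $(\mathbb Z/p)^2$ of $Qd(p)$, all $p+1$ linear forms have the same multiplicity. Therefore $N=a/(p+1)\ge1$, and $\zeta|_Z=0$.

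Set
$$d=8N+1,\qquad s=2d+1,\qquad M=p^{s+1}n .$$
Then $n\le M<m$, by (4.1).

### 4.2. A truncated resolution

We truncate the Bousfield–Kan construction [BK]. For a connected simplicial set $Y$, form the simplicial vector space $k[Y]$, and kill its homotopy above degree $M$ by truncating its normalized chain complex. Let $R_MY$ be the component containing the image of $Y$. Then $R_M$ is a monad, and
$$R_MY\simeq\prod_{1\le i\le M}K(H_i(Y;k),i).$$
Each $\xi\in H^i(Y)$ with $1\le i\le M$ extends linearly to a class $[\xi]\in H^i(R_MY)$. For $Y$ of finite type, these classes identify $H^*(R_MY)$ with $G_M(H^*Y)$, the free unstable algebra on $\bigoplus_{1\le i\le M}H^i(Y)$.

Put $Y^j=R_M^{j+1}X$. This is a cosimplicial $Qd(p)$-space under $X$. The unstable subalgebra $\Lambda=k\oplus k\alpha\cong H^*(S^n)$ agrees with $H^*(X)$ through degree $M$. Hence $H^*(Y^\bullet)=G_M^{\bullet+1}\Lambda$.

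Say that a chain complex *$s$-resolves* $\mathcal N$ if $H_0=\mathcal N$ and $H_j=0$ for $1\le j\le s$.

**Lemma 4.1.** *$H^*(Y^\bullet)$ $s$-resolves $\Lambda$.*

*Proof.* We first show that, in the category of unstable modules,
$$\operatorname{Ext}^j(\Sigma^ik,\Sigma^tk)=0\qquad\text{for }t>p^ji. \tag{4.3}$$
This holds for $i=0$ because $k$ is projective. For $i\ge1$, the loop functor and its derived functor [Sc, §1.7] give the algebraic EHP sequence
$$\operatorname{Ext}^j(\Sigma^{i-1}k,\Sigma^{t-1}k)\to\operatorname{Ext}^j(\Sigma^ik,\Sigma^tk)\to\operatorname{Ext}^{j-1}(\Sigma^{i'-1}k,\Sigma^{t-1}k).$$
Here $i'=pi$ for even $i$, and $i'=p(i-1)+2$ for odd $i$. Since $i'\le pi$, (4.3) follows by induction on $t$.

So the $j$-th term of the minimal free resolution of $\Sigma^nk$ is generated in degrees between $n$ and $p^jn$. Convert this resolution to a simplicial module by the Dold–Kan correspondence. Then apply the enveloping algebra functor
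$$\mathcal N\longmapsto\operatorname{Sym}(\mathcal N)\big/\big(\xi^p-\mathcal P^{|\xi|/2}\xi:\ |\xi|\text{ even}\big).$$
This gives a simplicial algebra $A_\bullet\to\Lambda$. For $j\le s+1$, the unstable algebra $A_j$ is free on generators in degrees between $1$ and $M$.

By the Poincaré–Birkhoff–Witt theorem, the associated graded of the enveloping algebra depends only on the underlying graded vector space. A weak equivalence of simplicial graded vector spaces is a simplicial homotopy equivalence, and every functor preserves those. So $A_\bullet\to\Lambda$ is a weak equivalence. The functor $G_M$ also factors through graded vector spaces, so $G_M^{i+1}A_\bullet\to G_M^{i+1}\Lambda$ is a weak equivalence for every $i$.

On the other hand, for $j\le s+1$ the counit $G_MA_j\to A_j$ has a section, so $G_M^{\bullet+1}A_j$ is a resolution of $A_j$. The lemma follows by comparing the two spectral sequences of the double complex $G_M^{\bullet+1}A_\bullet$. ∎

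We use the following results of Lannes [Ln, §4]; see also [DS]. There is an exact functor $\operatorname{Fix}$ from unstable $H^*(Z)$-modules to unstable modules. It commutes with suspension, sends $H^*(Z)$ to $k$, and kills finite modules. If $Y$ is a connected $Z$-space with finitely many nonzero homotopy groups, all finite $p$-groups, there is a natural isomorphism
$$\operatorname{Fix}H_Z^*(Y)\cong H^*(Y^{hZ}).$$

Put $F^j=\operatorname{Map}(EB,Y^j)^Z\simeq(Y^j)^{hZ}$. This is a cosimplicial $B/Z$-space.

**Lemma 4.2.** *$H^*(F^\bullet)$ $s$-resolves $k\oplus\Sigma^{2N-1}k$, where the first summand is spanned by $1$.*

*Proof.* Suppose that $H_Z^*(Y)\to H^*(Y)$ is onto through degree $M$. We claim that $H_Z^*(R_MY)\to H^*(R_MY)$ is onto in all degrees.

A lift of $\xi\in H^i(Y)$, with $1\le i\le M$, is represented by a $Z$-map $Y\to\operatorname{Map}(EZ,K(k,i))$. The target is a simplicial $kZ$-module, equivariantly weakly equivalent to $K(k,i)$ with trivial action. Truncation at $M$ does not change its homotopy type. Extending the map linearly and truncating therefore gives an equivariant lift of $[\xi]$. These classes generate $H^*(R_MY)$ as an unstable algebra, which proves the claim.

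The hypothesis holds for $X$ because $\zeta|_Z=0$. So each $H_Z^*(Y^j)$ is free over $H^*(Z)$, with quotient $H^*(Y^j)$. Filter by degree in $H^*(Z)$ and apply Lemma 4.1. We find that $H_Z^*(Y^\bullet)$ $s$-resolves a module $\mathcal N$ that is free on $1$ and a lift $\tilde\alpha$ of $\alpha$.

The map $\mathcal N\to H_Z^*(X)$ is an isomorphism below degree $m$, and the coboundary sends $\tilde\alpha$ to $U$. So in $\mathcal N/H^*(Z)$ the Bockstein of $\tilde\alpha$ is zero, and its reduced powers are given by (4.2). Thus
$$\mathcal N/H^*(Z)\cong\Sigma^{2N-1}z^{a-N}H^*(Z).$$
The ideal $z^{a-N}H^*(Z)$ has finite codimension in $H^*(Z)$, so $\operatorname{Fix}$ sends it to $k$. The lemma now follows from exactness of $\operatorname{Fix}$. ∎

### 4.3. The Euler class of the missing fixed sphere

Let $\mathbf E$ be the $d$-skeleton of $E(B/Z)$. For $C\le\bar P$ and a spectrum $T$ with $B/Z$-action, put
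$$h_C^*(T)=H^*(\mathbf E_+\wedge_CT).$$
This is a module over $h_C^*(S^0)=H^*(\mathbf E/C)$, a ring which agrees with $H^*(C)$ below degree $d$.

Let $T^j$ be the cofibre of $\Sigma^\infty F^j_+\to S^0$, and let $T_j=\operatorname{Tot}_jT^\bullet$ be the partial totalization in spectra. There are compatible equivariant maps $S^0\to T_j$. Define the ideal
$$I_C=\operatorname{im}\big(h_C^*(T_d)\to H^*(\mathbf E/C)\big).$$
It is closed under Steenrod operations. It contains the image of $h_C^*(T_0)$, which is the kernel of $H^*(\mathbf E/C)\to H^*(\mathbf E\times_CF^0)$. The ideal $I_{\bar P}$ is also stable under $B/P$.

**Lemma 4.3.** *There is a class $e\in H^{2N}(\bar P)$ such that $I_C=(e|_C)$ for every $C\le\bar P$.*

*Proof.* The cohomology of the tower $\{T_j\}$ forms an exact couple whose term $E^2_j$ is the $j$-th homology of $H^*(T^\bullet)$. By Lemma 4.2, $E^2_0=\Sigma^{2N}k$ and $E^2_j=0$ for $1\le j\le s$. Let $J_j$ be the image of $H^*(T_j)\to H^*(T_{j+1})$. The derived couple gives $J_0\cong E^2_0$ and exact sequences
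$$E^2_{j+1}\to J_{j-1}\to J_j\to E^2_j .$$
So for $1\le j\le s$ there are compatible nonzero classes $\theta_j\in H^{2N}(T_j)$, with $\theta_j$ spanning the image of $H^*(T_{j-1})$. They are $\bar P$-invariant because $\bar P$ is a $p$-group.

We extend these classes over the skeleta of $\mathbf E/\bar P$. By invariance, $\theta_1$ extends over the $1$-skeleton. Suppose that $\theta_{i-1}$ has been extended over the $(i-1)$-skeleton, where $2\le i\le d$. The obstruction to extending further is a cellular $i$-cochain with values in $H^{2N+1-i}(T_{i-1})$. This group maps to zero in $H^*(T_i)$, so $\theta_i$ extends over the $i$-skeleton. We obtain a class $\Theta\in h_{\bar P}^{2N}(T_d)$ that restricts to $\theta_d$ on a fibre.

View the cochains of $T_j$ as a homotopy coherent local system of complexes $\mathcal K_j$ on $\mathbf E/C$. Its hypercohomology is $h_C^*(T_j)$. For $d\le j\le s$, the class $\Theta$ gives compatible maps $k[-2N]\to\mathcal K_j$. Their cones $\mathcal K_j'$ have fibre cohomology $H^*(T_j)/k\theta_j$.

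Each map $\mathcal K'_j\to\mathcal K'_{j+1}$ is zero on fibre cohomology, so it raises the skeletal filtration on hypercohomology. The base has dimension $d$, so the composite of $s-d=d+1$ such maps is zero on hypercohomology. Hence the image of $h_C^*(T_d)$ in $h_C^*(T_s)$ consists of multiples of $\Theta$.

The map $h_C^*(T_d)\to h_C^*(S^0)$ factors through $h_C^*(T_s)$. So we may take $e$ to be the image of $\Theta$. ∎

### 4.4. The contradiction

Let $C=E/Z$ have order $p$, and let $\ell$ generate $H^2(C)$. The class $\zeta$ vanishes in $H_P^*(Y^0)$, since it is the transgression of the fundamental class of $Y^0\simeq K(k,n)$. Hence $f_E$ vanishes in
$$H_E^*(F^0)\cong H^*(Z)\otimes H_C^*(F^0).$$
The coefficient of $z^{a-N}$ in $f_E$ is a nonzero multiple of $\ell^N$. So $\ell^N\in I_C$, and therefore $e|_C\ne0$.

Let $\bar e\in k[x,y]$ be the image of $e$ modulo nilpotents. It has degree $N\ge1$ and is nonzero on every subgroup of order $p$. So all its linear factors are irrational.

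The line spanned by $e$ is the degree $2N$ part of $I_{\bar P}$, and is therefore stable under $B/P$. The matrix $\operatorname{diag}(1,t,t^{-1})$ acts on $\bar P$ with eigenvalues $t^{-1}$ and $t^2$. It thus multiplies the roots of $\bar e$ by $t^{\pm3}$. So each root has at least $(p-1)/3$ distinct conjugates, and its multiplicity $\mu$ satisfies $\mu(p-1)\le3N$.

The class $\mathcal P^\mu e$ then has degree $2N+2\mu(p-1)\le8N<d$. By Lemma 4.3 it is a multiple of $e$ in $H^*(\bar P)$. So $\bar e\mid\mathcal P^\mu\bar e$, contradicting Lemma 2.2. This proves Theorem C. ∎

## 5. Nearly equal dimensions: proof of Theorem D

### 5.1. Steenrod closed ideals at $p$

Let $p\ge5$. Dickson's theorem gives $A:=\mathbb F_p[x,y]^{SL_2(p)}=\mathbb F_p[L,Q]$, where
$$L=xy^p-x^py,\qquad Q=(xy^{p^2}-x^{p^2}y)/L$$
have degrees $p+1$ and $p(p-1)$. Put $K=L^{p-1}$ and $U=1+Q+K$. Direct calculation gives
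$$\mathcal PL=LU,\qquad \mathcal PQ=(Q+K)U^{p-1}-K^p .$$
In particular, $\mathcal P^pQ=-Q^2$ and $\mathcal P^1h=Kh'$, where $h'=\partial h/\partial Q$. The homogeneous parts $A_{p-1}$ and $A_{2p-2}$ are zero. The parts $A_{p(p-1)}$ and $A_{2p(p-1)}$ are spanned by $Q$ and $Q^2$.

If a form $h\in A$ is prime to $L$, then $p(p-1)$ divides $\deg h$, and every exponent of $L$ in $h$ is divisible by $p$. Such an $h$ is a $p$-th power exactly when $h'=0$.

A *closed pair* consists of two coprime nonconstant forms in $A$ that generate a $\mathcal P$-stable ideal. We use two reductions.

**(R1)** If $(L^if,g)$ is a closed pair and $f$ is nonconstant, then so is $(f,g)$. Indeed, $(f,g)$ is the ideal quotient $(L^if,g):L^i$, and $U$ is invertible modulo $(L^if,g)$.

**(R2)** If $(f^p,g^p)$ is a closed pair, then so is $(f,g)$. This holds because $A$ is free over $A^p$.

**Lemma 5.1.** *If $(h,Lh')$ is a closed pair, then $\deg h=p^e-p$ for some $e\ge2$.*

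*Proof.* If $h'$ is constant, then $\deg h=p^2-p$. Otherwise $(h,h')$ is closed by (R1). For degree reasons, $Kh''=\mathcal P^1h'$ lies in $A_{p-1}h'=0$. So $h=Qh_1^p+h_0^p$ for some forms $h_0,h_1$, and $h'=h_1^p$.

By (R2), $(h_1,h_0)$ is closed, and $\deg h_0=\deg h_1+p-1$. Degrees force $\mathcal P^1h_1=ch_0$ for a scalar $c$, and $\mathcal P^1h_0=0$. Therefore
$$\mathcal P^ph=-Q^2h_1^p+cQh_0^p .$$
In this degree, the ideal $(h,Lh')$ is spanned by $Qh$. Hence $c=-1$, that is, $h_0=-Kh_1'$. By (R1), $(h_1,Lh_1')$ is closed. Since $\deg h=p\deg h_1+p(p-1)$, the result follows by induction. ∎

**Proposition 5.2.** *If a closed pair $(f,g)$ has degrees $a<b<3a/2$, then $a$ or $b$ is a difference of two powers of $p$.*

*Proof. Case 1: $f=L^ih^r$, where $r$ is a power of $p$, $h$ is prime to $L$, and $h'\ne0$.*

By (R1), the pair $(h^r,g)$ is closed. So
$$(Kh')^r=\mathcal P^r(h^r)=\lambda h^r+\nu g .\tag{5.1}$$
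Here $\nu\ne0$ because $h\nmid Kh'$, and $\deg\nu<r(p-1)$.

For $0<t<r$, the operation $\mathcal P^t$ kills $r$-th powers. Write $\mathcal P^tg\equiv w_tg\pmod{h^r}$, with $w_0=1$. Applying $\mathcal P^t$ to (5.1) shows that $h^r$ divides $\sum_{t'}w_{t'}\mathcal P^{t-t'}\nu$. This sum has degree less than $2r(p-1)\le\deg h^r$, so it is zero. By induction, $\nu\mid\mathcal P^t\nu$ for all $t<r$.

An irrational factor of $\nu$ has at least $p$ conjugates under $SL_2(p)$, so its multiplicity is less than $r$. By Lemma 2.2 there is no such factor. Hence, after rescaling $g$, we have $\nu=L^j$ with $j<r$. Now (5.1) gives
$$g=\gamma h^r+L^{-j}(Kh')^r,\qquad\gamma\in A .$$
By (R1) and (R2), $(h,Lh')$ is closed. Lemma 5.1 then yields
$$a=r(p^e-p)+i(p+1),\qquad b=r(p^e-1)-j(p+1).$$

It remains to show that $i>0$ implies $j=0$. If $i>0$, then $g$ and $\gamma$ are prime to $L$. For $0<t<r$,
$$\mathcal P^t(L^j\gamma)\,h^r=\mathcal P^t(L^jg)\in(L^{i+j}h^r,\ L^jg).$$
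In such an expression, the coefficient of $L^jg$ is divisible by $h^r$ and has degree $t(p-1)$, so it vanishes. Thus $L^{j+1}$ divides $\mathcal P^t(L^j\gamma)$.

Modulo $y^{j+1}$, the form $L^j\gamma$ is a nonzero multiple of $y^jx^{r(p-1)-j}$. So $\binom{r(p-1)-j}{t}\equiv0\pmod p$ for $0<t<r$. Hence $r\mid j$, and $j=0$.

*Case 2: $f=L^i$.*

Write $g=Q^l+cL^sQ^{l-d}+O(L^{s+1})$ with $c\ne0$, taking $s=\infty$ if $g=Q^l$. For finite $s$, homogeneity gives $dp(p-1)=s(p+1)$. Write $l=l_0r$, where $r$ is a power of $p$ and $p\nmid l_0$. Put $s_0=r(p-1)$.

We claim that $i\le s_0$. Suppose not, and work in $\mathbb F_p((Q))[L]$ modulo $L^{\min(s,s_0)+1}$. Since the pair is closed, $\mathcal Pg/g$ has no pole at $Q=0$. The formulas for $\mathcal PL$ and $\mathcal PQ$ give
$$U^{-l(p-1)}\,\frac{\mathcal Pg}{g}=1+l_0L^{s_0}Q^{-r}+cL^sQ^{-d}\big((1+Q)^{-s/p}-1\big).$$

* If $s>s_0$, the second term has a pole.
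* If $s<s_0$, the third term has a pole, because the bracket vanishes to order at most $s/p<d$.
* If $s=s_0$, put $t=Q^{r/p}$. The coefficient of $L^s$ is $l_0t^{-p}+c(t^{-p}-t^{-1})/(1+t^p)$, in which $t^{-1}$ has coefficient $-c\ne0$.

Each case is a contradiction, which proves the claim. So $a\le r(p^2-1)$, while $b=l_0rp(p-1)$. If $l_0\ge2$, then $b/a\ge2p/(p+1)>3/2$. Hence $l_0=1$ and $b=rp^2-rp$. ∎

### 5.2. Arithmetic conditions on the dimensions

**Proposition 5.3.** *Let $p\ge5$, and suppose that $SL_3(p)$ or $PSL_3(p)$ has a $(2a-1,2b-1)$-complex with $a<b$. Then $a\ge p+1$, and $p-1$ divides $3a$ and $3b$. If also $b<3a/2$, then $\{a,b\}$ contains a difference of two powers of $p$ and a difference of two powers of $2$.*

*Proof.* Let $E$ be the normal subgroup $(\mathbb Z/p)^2$ of $Qd(p)$. Its normalizer in the ambient group acts on it through the group $\Gamma\le GL_2(p)$ of matrices whose determinant is a cube. In Lemma 2.1, the form $f$ is $\Gamma$-invariant, and $g$ is invariant modulo $f$. The obstruction to choosing $g$ invariant lies in $H^1(\Gamma;S)$.

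We show that this group is zero. Let $C\le\Gamma$ be the Sylow $p$-subgroup generated by $y\mapsto y+x$. It is normalized by the element $\iota\in\Gamma$ with $\iota x=-x$ and $\iota y=y$. Expand $S$ in powers of the invariant $y^p-x^{p-1}y$. This writes $S$ as a sum of $C$-free modules and copies of the homogeneous parts $S_j$ with $j\le p-2$. For these,
$$H^1(C;S_j)\cong\operatorname{Hom}(C,S_j/xS_{j-1}),$$
on which $\iota$ acts by $-1$. So $H^1(C;S)^\iota=0$, and hence $H^1(\Gamma;S)=0$.

We may therefore take $f,g\in S^\Gamma\subset A$. This gives $a\ge p+1$. The divisibility follows because $\Gamma$ contains the scalars $t^3$. Since $S$ is free over $A$, the ideal $(f,g)A$ is the kernel of $A\to H^*(X/E;\mathbb F_p)$. So $(f,g)$ is a closed pair, and Proposition 5.2 applies.

Both groups contain $A_4$, generated by diagonal sign matrices and a cyclic permutation matrix. By the classification in [RSY, Theorems 1.2 and 1.3], one of the following holds:

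* $\{2a,2b\}=\{3k,2l\}$, where $k$ is at most the $2$-part of $l$ (the fibered ideals);
* one of $2a,2b$ has the form $2^i(2^j-2)$ (the twisted and mixed ideals).

In the first case, if $l$ is not a power of $2$, then $2l\ge6k$, contrary to $b<3a/2$. So one of $2a,2b$ is a difference of two powers of $2$. The same then holds for one of $a,b$. ∎

### 5.3. Linear forms in logarithms

We use Baker's theorem in the following form [BW]. There is an effective absolute constant $c$ with the following property. Let $r_1,r_2,r_3$ be positive rationals whose numerators and denominators are at most $H_1,H_2,H_3$, where $H_i\ge3$. Let $k_i$ be integers with $|k_i|\le H$, where $H\ge3$. If $\prod r_i^{k_i}\ne1$, then
$$\Big|\prod r_i^{k_i}-1\Big|\ge\exp(-c\log H_1\log H_2\log H_3\log H).$$
The iteration below follows Stewart's method for integers with few digits in two bases [St].

*Proof of Theorem D.* Suppose that $0<b-a\le C\log b$. By Proposition 5.3, $b>p$, so $b$ is large and $b<3a/2$. Also
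$$p-1\le3(b-a)\le3C\log b .$$
Put $\lambda=\log\log b$, so that $\log p=O(\lambda)$. All implied constants depend only on $C$. Baker's theorem gives:

$(*)$ If $2^i\mu$ and $p^j\nu$ are distinct integers in $[b/2,2b]$, where $\mu,\nu\le\exp O(\lambda^k)$ are positive integers, then they differ by at least $b\exp(-O(\lambda^{k+2}))$.

By Proposition 5.3, the set $\{a,b\}$ contains numbers $c_2=2^i-2^{i'}$ and $c_p=p^j-p^{j'}$. They differ by at most $C\log b$.

Apply $(*)$ to $2^i$ and $p^j$. It shows that one of $2^{i'},p^{j'}$ is at least $b\exp(-O(\lambda^2))$. If it is $2^{i'}$, then $c_2=2^{i'}\mu$ is even and $\mu\le\exp O(\lambda^2)$, so $(*)$ applies to $c_2$ and $p^j$. In the other case it applies to $2^i$ and $c_p$. Either way,
$$\min(2^{i'},p^{j'})\ge b\exp(-O(\lambda^4)).$$

So $2^{i'}p^{j'}>b$, which forces $c_2\ne c_p$. A last application of $(*)$ gives
$$C\log b\ge|c_2-c_p|\ge b\exp(-O(\lambda^6)).$$
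This is false for large $b$, and hence for large $p$. ∎

## 6. Proof of Theorem A

Let $p\ge5$, and let $X$ be an $(n,m)$-complex for $SL_3(p)$ or $PSL_3(p)$. The group contains both $A_4$ and $Qd(p)$. By Oliver's theorem [O], $A_4$ has no $(n,n)$-complex, so $n<m$. Lemma 2.1 at the prime $p$ gives $n=2a-1$ and $m=2b-1$. Proposition 5.3 gives $a\ge p+1$.

By Theorem C,
$$\frac{\log b}{a}\le\frac{\log a}{a}+\frac{16\log p}{p+1}+\frac{4\log p}{a}\le\frac{21\log(p+1)}{p+1}.$$
Let $C$ be the constant of Theorem B. For large $p$, this inequality gives $C\log b<a$. Theorem B then forces $b-a\le C\log b$, which contradicts Theorem D. All the constants used are effective. ∎
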